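\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\mathbf f}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Uniform null controllability and time optimal controls\\ for parabolic equations in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider heat equations in dimension $d\ge3$ whose diffusion matrix is a function of a rapidly oscillating Gaussian field, as in stochastic homogenization. The matrix may be anisotropic and merely H\"older continuous. We prove that, outside an event of probability $O(\eps^q)$ for every $q$, the equation is null controllable from any given open set and in any time, at a cost independent of the scale $\eps$ of the oscillations. It follows that the time optimal controls steering the state exactly to zero converge to those of the homogenized equation. We also prove that, at a fixed scale and on any Lipschitz domain, these equations are almost surely null controllable, although unique continuation is false in the H\"older class. The main tool is a spectral inequality which, at high frequencies, is deduced from the randomness of the medium without any Carleman estimate.
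\end{abstract}

\noindent{\bf Key words.} null controllability, time optimal control, stochastic homogenization, spectral inequality, rough coefficients

\smallskip
\noindent{\bf AMS subject classifications.} 93B05, 93B07, 93C20, 35B27, 35R60

\section{Introduction}\label{sec:intro}

This paper is about steering heat equations exactly to zero in finely heterogeneous random media, and about the behavior of the fastest such controls when the size of the heterogeneities vanishes. We start from the problem which motivates it. Let $d\ge3$, let $\Omega\subset\R^d$ be a bounded connected open set with smooth boundary, and let $\omega\subset\Omega$ be open and nonempty. Let $a$ be a stationary random field of symmetric, uniformly elliptic matrices. A typical example is
\[
a(y)=a_1+\tanh(g(y))\,a_2\qquad(y\in\R^d),
\]
where $a_1>a_2>0$ are constant matrices and $g$ is the centered Gaussian field with covariance ${\rm e}^{-|y-y'|}$. For $\eps>0$ we put $a_\eps(x)=a(x/\eps)$ and consider the system
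\begin{equation}\label{eq:heat}
\left\{\begin{array}{ll}
\dot z-\dv(a_\eps\nabla z)=\chi_\omega u&\quad(x\in\Omega,\ t>0),\\
z=0&\quad(x\in\partial\Omega,\ t>0),\\
z(\cdot,0)=\psi\in L^2(\Omega).
\end{array}\right.
\end{equation}
Its solution is denoted by $z_\eps(\cdot\,;\psi,u)$. The index $\eps=0$ refers to the same system with the constant homogenized matrix $a_0$. Given $\psi\ne0$, $M>0$ and $p\in\{2,\infty\}$, the time optimal control problem with point target is
\[
(TP)_\eps\qquad \tau_\eps^*=\min\big\{t\ \big|\ z_\eps(t;\psi,u)=0\ \text{ for some $u$ with }\|u\|_{L^\infty((0,\infty);L^p(\omega))}\le M\big\}.
\]

For periodic media and a target ball of positive radius, Tucsnak, Wang and Wu \cite{TWW} proved that the optimal times and controls converge as $\eps\to0$. They left point targets open, and traced the difficulty to the lack of observability estimates that are uniform in $\eps$ when $d>1$. In one dimension such estimates are due to L\'opez and Zuazua \cite{LZ} for periodic densities and to Alessandrini and Escauriaza \cite{AE} for arbitrary measurable coefficients. B\'arcena-Petisco and Tucsnak \cite{BT} recently obtained the convergence of time optimal controls with point target, again for $d=1$. In several dimensions, unique continuation at large scales has been studied for periodic elliptic equations by Kenig and Zhu \cite{KZ} and by Armstrong, Kuusi and Smart \cite{AKS}. We know of no uniform null controllability result for multidimensional random media.

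Two obstacles have to be overcome. The first is that the Carleman estimates behind the classical theory \cite{LR,FI} degenerate with the Lipschitz constant of $a_\eps$, whereas homogenization says nothing about wavelengths below $\eps$. The second is that, in the example above, $a$ is not Lipschitz on any open set. For H\"older matrices in dimension $d\ge3$, unique continuation fails (Pli\'s \cite{Plis}, Miller \cite{Miller}) and eigenfunctions can have compact support (Filonov \cite{Fil}). Thus null controllability is in question even for a fixed $\eps$.

One consequence of our main theorem, proved in Section \ref{sec:final}, is the following.

\begin{proposition}\label{prop:time}
Let $a$ be as in the example above or, more generally, satisfy {\rm(C1)--(C4)} below. Let $(\eps_j)$ be a sequence in $(0,1]$ with $\sum_j\eps_j^q<\infty$ for some $q>0$. Then, almost surely, the following holds for all $\psi$, $M$ and $p$. Each problem $(TP)_{\eps_j}$ has a solution, and for any choice of optimal controls $u^*_{\eps_j}$, extended by zero after the optimal time,
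\[
\tau^*_{\eps_j}\to\tau_0^*,\qquad u^*_{\eps_j}\to u_0^*\quad\text{strongly in }L^2((0,\infty);L^2(\omega)).
\]
\end{proposition}

We now describe the general framework. The diffusion matrix is $a(y)=F(y,g(y))$, where $g=(g_1,\dots,g_{n_0})$, and we use the following assumptions.

\medskip
\noindent(C1) The $g_i$ are independent, centered, stationary Gaussian fields on $\R^d$. Their covariances $c_i$ are $O(|y|^{-d-1})$ and, for some $\nu'\ge\nu>0$ and $C>0$,
\[
C^{-1}(1+|\xi|)^{-d-2\nu'}\le\widehat c_i(\xi)\le C(1+|\xi|)^{-d-2\nu}\qquad(\xi\in\R^d).
\]
(C2) The matrices $F(y,s)$ are symmetric, with $m_1I\le F\le m_2I$ and $m_1>0$. For some $0<\alpha<\min\{\nu,1\}$, the maps $F$ and $\partial_{s_1}F$ are bounded, uniformly $\alpha$-H\"older in $y$ and uniformly Lipschitz in $s$.

\smallskip
\noindent(C3) There is $C>0$ such that $|\partial_{s_1}F(y,s)\xi|\ge C^{-1}{\rm e}^{-C|s|}|\xi|$ for all $y$, $s$ and $\xi$.

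\smallskip
\noindent(C4) $F$ does not depend on $y$.

\medskip
Assumption (C1) holds for all Mat\'ern covariances. Let $A_\eps=-\dv(a_\eps\nabla)$ with Dirichlet conditions, and let $V_\lambda(A_\eps)$ be the span of its eigenfunctions with eigenvalues at most $\lambda$. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$. Here are our main results.

\begin{theorem}\label{th:main}
Assume {\rm(C1)--(C4)} and let $\frac34<\gamma<1$. There exist a deterministic constant $C$ and events $\mathcal E_\eps$, with $\Prob(\mathcal E_\eps)\ge1-C_q\eps^q$ for every $q>0$, such that on $\mathcal E_\eps$
\begin{equation}\label{eq:spectral}
\|f\|\le{\rm e}^{C\lambda^\gamma}\|f\|_{L^1(\omega)}\qquad(\lambda\ge1,\ f\in V_\lambda(A_\eps)).
\end{equation}
Moreover, on $\mathcal E_\eps$, for every $T>0$ and $\psi\in L^2(\Omega)$ there is a control $u$ such that
\begin{equation}\label{eq:cost}
z_\eps(T;\psi,u)=0,\qquad\|u\|_{L^\infty(\omega\times(0,T))}\le C\exp\big(CT^{-\gamma/(1-\gamma)}\big)\|\psi\|.
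\end{equation}
\end{theorem}

\begin{theorem}\label{th:rough}
Assume {\rm(C1)--(C3)}, and suppose only that $\partial\Omega$ is Lipschitz. Fix $\eps\in(0,1]$ and $\frac d{2(d-1)}<\gamma<1$. Almost surely, for every nonempty open $\omega\subset\Omega$, the conclusions \eqref{eq:spectral} and \eqref{eq:cost} hold with a finite random constant $C$.
\end{theorem}

The idea of the proof is as follows. The space $V_\lambda(A_\eps)$ has dimension $O(\lambda^{d/2})$. If the gradient of one of its elements drops by a large power of $\lambda$ between two nearby points, a near cancellation has occurred, and the local randomness makes this unlikely. We show that no element has many more than $\lambda^{d/2}$ such drops at one level and one scale. On the other hand, a total decay ${\rm e}^{-K}$ forces about $K^d$ drops at some scale, shared among $K$ levels. Hence $K^{d-1}\lesssim\lambda^{d/2}$, up to logarithms. This argument works down to $\lambda\approx\eps^{-4/3}$, and homogenization covers the lower frequencies.

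Several ingredients have well known ancestors. The separate treatment of low and high frequencies follows \cite{LZ}. Our probabilistic estimate is a quantitative form of parametric transversality (see Uhlenbeck \cite{Uh}), proved by the net argument used for tall random matrices (see \cite{LPRT}). Ding and Smart \cite{DS} used randomness to obtain unique continuation on the lattice $\Z^2$, by a different method. Counting the cubes in which a function grows fast is a familiar device in nodal geometry, see Logunov \cite{Log}.

Section \ref{sec:approx} treats the low frequencies. Section \ref{sec:back} collects deterministic estimates, and Section \ref{sec:random} contains the probabilistic argument. The two theorems are proved in Section \ref{sec:proof}. In Section \ref{sec:final} we give examples, prove Proposition \ref{prop:time} and list some questions. Two standard arguments are written out in the Appendix.

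\section{Some approximation results for the resolvents}\label{sec:approx}

In this section $\partial\Omega$ is smooth and (C1)--(C4) hold. We use the following result on correctors, see Gloria, Neukamm and Otto \cite{GNO} and Josien and Otto \cite{JO}. Since $d\ge3$, there exist a deterministic symmetric matrix $a_0>0$, stationary scalar fields $\phi_i$ and stationary skew-symmetric matrix fields $\sigma_i$ such that
\begin{equation}\label{eq:corr}
q_i:=a(e_i+\nabla\phi_i)=a_0e_i+\dv\sigma_i,\qquad-\Delta\sigma_{ijl}=\partial_jq_{il}-\partial_lq_{ij},
\end{equation}
and the $H^1$ norm of $(\phi,\sigma)$ on a unit ball has finite moments of all orders.

By Fernique's theorem, the $C^\alpha$ norm of $g$ on a unit ball has Gaussian tails. Local Schauder estimates then show that the supremum of $|\phi|+|\nabla\phi|+|\sigma|$ on a unit ball has finite moments of all orders. Covering $\Omega/\eps$ by $O(\eps^{-d})$ unit balls, we see that $\Theta_\eps=1+\sup_{\Omega/\eps}(|\phi|+|\nabla\phi|+|\sigma|)$ satisfies
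\begin{equation}\label{eq:theta}
\Prob(\Theta_\eps>\eps^{-\kappa})\le C_{\kappa,q}\,\eps^q\qquad(\kappa,q>0).
\end{equation}

\begin{proposition}\label{prop:res}
For $\mu\ge1$ we have $\|(A_\eps+\mu^2)^{-1}-(A_0+\mu^2)^{-1}\|_{\mathcal L(L^2(\Omega))}\le C\eps\Theta_\eps^2/\mu$.
\end{proposition}

The proof adapts the duality argument of the periodic theory \cite{Shen} and is given in the Appendix. We use this estimate to transfer a Carleman inequality from $A_0$ to $A_\eps$.

\begin{proposition}\label{prop:low}
Let $\gamma_0>\frac34$ and let $\omega'\subset\Omega$ be open and nonempty. There are $\kappa,\eps_0,C>0$ such that, if $\eps\le\eps_0$, $\Theta_\eps\le\eps^{-\kappa}$ and $1\le\lambda\le2\eps^{-1/\gamma_0}$, then
\[
\|f\|\le{\rm e}^{C\sqrt\lambda}\sup_{|s|\le3}\|\cosh(s\sqrt{A_\eps})f\|_{L^2(\omega')}\qquad(f\in V_\lambda(A_\eps)).
\]
\end{proposition}

\begin{proof}
Let $\mathbb T=\R/8\Z$ and $P_\eps=-\partial_s^2+A_\eps$ on $\Omega\times\mathbb T$. Choose a smooth $\varphi_1:\overline\Omega\to[0,1]$ which vanishes on $\partial\Omega$, is positive in $\Omega$, and has all its critical points in $\omega'$ (see \cite{FI}). Choose a smooth $\varphi_2$ on $\mathbb T$, equal to $2$ for $|s|\le1$ and to $0$ for $2\le|s|\le4$. Put $\varphi={\rm e}^{\beta(\varphi_1+\varphi_2)}$ and $\|V\|_\theta=\|{\rm e}^{\theta\varphi}V\|_{L^2(\Omega\times\mathbb T)}$. For a fixed large $\beta$ and all large $\theta$, the classical Carleman estimate with Dirichlet conditions \cite{LR,LLR} gives
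\begin{equation}\label{eq:carl}
\theta^{3/2}\|V\|_\theta\le C\|P_0V\|_\theta+C\theta^{3/2}\|\chi_{\omega'}V\|_\theta\qquad(V\in H^2\cap H^1_0(\Omega\times\mathbb T)).
\end{equation}
We take $\theta=D\sqrt\lambda$ with a large constant $D$, and set $\mu=\theta\log(1/\eps)$ and $R_\eps=(P_\eps+\mu^2)^{-1}$.

Consider the entire function $z\mapsto{\rm e}^{z\varphi}(R_0-R_\eps){\rm e}^{-z\varphi}$. On the imaginary axis its norm is at most $C\eps\Theta_\eps^2/\mu$, by Proposition \ref{prop:res} and Fourier series in $s$. For $0\le{\rm Re}\,z\le c\mu$ its norm is at most $4/\mu^2$, since the operators conjugated by ${\rm e}^{({\rm Re}\,z)\varphi}$ remain coercive. As $\theta/\mu=1/\log(1/\eps)$, the three lines theorem shows that its norm at $z=\theta$ is at most
\[
\delta=C\eps^{1-2\kappa}/\mu.
\]
Since $\theta^{3/2}\le C\eps^{-3/(4\gamma_0)}$ and $\gamma_0>\frac34$, we can fix $\kappa$ so that $\mu^4\delta=o(\theta^{3/2})$, uniformly in $\lambda$, as $\eps\to0$.

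Let $U=\zeta(s)\cosh(s\sqrt{A_\eps})f$, where $\zeta$ is a cutoff equal to $1$ for $|s|\le2$ and supported in $|s|<3$. Put $H=P_\eps U$ and $V=R_0(H+\mu^2U)$. Then
\[
P_0V=H+\mu^2(U-V),\qquad\|V-U\|_\theta\le\delta\big(\|H\|_\theta+\mu^2\|U\|_\theta\big).
\]
Inserting this in \eqref{eq:carl} and absorbing the error terms, we obtain for small $\eps$
\[
\|U\|_\theta\le C\|H\|_\theta+C\|\chi_{\omega'}U\|_\theta.
\]
Now $\|U\|_\theta\ge\exp(\theta{\rm e}^{2\beta})\|f\|$. The function $H$ is supported in $2\le|s|\le3$, so that $\|H\|_\theta\le C\exp(\theta{\rm e}^\beta+4\sqrt\lambda)\|f\|$. This term is absorbed when $D$ is large, and the result follows.
\end{proof}

\section{Some background on sums of eigenfunctions and heat kernels}\label{sec:back}

This section is deterministic. The domain $\Omega$ is Lipschitz, and $A=-\dv(a\nabla)$ is a Dirichlet operator with $m_1I\le a\le m_2I$. Its heat kernel obeys Aronson's bound \cite{Ar}
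\[
0\le G_t(x,y)\le Ct^{-d/2}{\rm e}^{-c|x-y|^2/t}\qquad(t>0).
\]
In particular,
\begin{equation}\label{eq:weyl}
\dim V_\lambda(A)\le C\lambda^{d/2},\qquad\|f\|_{L^\infty(\Omega)}\le C\lambda^{d/4}\|f\|\qquad(f\in V_\lambda(A)).
\end{equation}

\begin{lemma}\label{lem:wave}
Let $\omega'\Subset\omega$. There are $C>0$ and $\vartheta\in(0,1)$ such that, for $\lambda\ge1$ and $f\in V_\lambda(A)$ with $\|f\|=1$,
\[
\|\cos(z\sqrt A)f\|_{L^2(\omega')}\le{\rm e}^{C\sqrt\lambda}\|f\|_{L^2(\omega)}^\vartheta\qquad(z\in\mathbb C,\ |z|\le3).
\]
\end{lemma}

\begin{proof}
By the finite speed of propagation for the wave equation, the left-hand side is at most $\|f\|_{L^2(\omega)}$ on a fixed real interval $[-t_0,t_0]$. It is at most ${\rm e}^{4\sqrt\lambda}$ for $|z|\le4$. Apply the two constants theorem in the disc of radius $4$ slit along that interval.
\end{proof}

In the rest of the section $\lambda$ is large, $\lambda^{-1}\le h\le\lambda^{-1/2}$, and the H\"older seminorm of $a$ satisfies
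\begin{equation}\label{eq:holder}
[a]_\alpha\le h^{-\alpha}.
\end{equation}
With $f\in V_\lambda(A)$ we associate the $\ell^2$-valued function
\[
\ff=(f_j)_{j\ge0},\qquad f_j=(A/2\lambda)^jf.
\]
Thus $\|f_j\|\le2^{-j}\|f\|$ and $A\ff=2\lambda S\ff$, where $S$ is the left shift. We write $|\nabla\ff|^2=\sum_j|\nabla f_j|^2$.

\begin{lemma}\label{lem:local}
Let $f\in V_\lambda(A)$. If $s\le h$ and $B(x,s)\subset\Omega$, then
\begin{equation}\label{eq:schauder}
\sup_{B(x,s/2)}|\nabla\ff|\le Cs^{-1-d/2}\|\ff\|_{L^2(B(x,s))},\qquad[\nabla\ff]_{\alpha,B(x,s/2)}\le Cs^{-\alpha}\sup_{B(x,s)}|\nabla\ff|.
\end{equation}
Moreover, there are $c>0$ and $C_0\ge1$ such that, if $\|f\|=1$, then $|\nabla f|\ge c$ on some cube of side $\lambda^{-C_0}$ whose distance to $\partial\Omega$ is at least $\lambda^{-C_0}$.
\end{lemma}

\begin{proof}
Scalar elliptic estimates \cite[Ch.~8]{GT} extend to $\ff$ by pairing with unit vectors of $\ell^2$. The function $|\ff|$ satisfies $A|\ff|\le2\lambda|\ff|$ weakly, and $\lambda s^2\le1$. Local boundedness of subsolutions and the Schauder estimate give the first inequality.

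For the second, let $\Gamma=\sup_{B(x,s)}|\nabla\ff|$. Testing the equation against a bump function shows that a weighted mean of $\lambda S\ff$ on $B(x,s)$ has norm at most $C\Gamma/s$. The oscillation of $\lambda S\ff$ on this ball is at most $2\lambda s\Gamma\le2\Gamma/s$. Hence $|A\ff|\le C\Gamma/s$ there, and we apply the Schauder estimate to $\ff-\ff(x)$.

Finally, let $\|f\|=1$. By \eqref{eq:weyl} and the De Giorgi estimate up to the boundary, $f$ has a H\"older norm on $\overline\Omega$ which is polynomial in $\lambda$. Join a point where $|f|\ge|\Omega|^{-1/2}$ to the nearest boundary point by a segment. Along it, $|f|$ falls below $\frac12|\Omega|^{-1/2}$ while the distance to $\partial\Omega$ is still at least $\lambda^{-C}$. So $|\nabla f|\ge2c$ at a point at distance at least $\lambda^{-C}$ from $\partial\Omega$. We conclude by \eqref{eq:schauder}.
\end{proof}

Let $\Pi$ be the orthogonal projection on $V_{32\lambda}(A)$ and let $\Pi^\perp=I-\Pi$. Given $L\ge1$ and $0<r\le h/L$, set $t_r=(Lr)^2$. We denote by $\mathcal K_t(x,y)$ the matrix obtained by applying $\nabla_x\nabla_y$ to the kernel of ${\rm e}^{-tA}$ if $t\le t_r$, and to the kernel of $\Pi^\perp{\rm e}^{-tA}$ if $t>t_r$.

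\begin{lemma}\label{lem:kernel}
For all sufficiently large $L$, and for points at distance at least $Lr$ from $\partial\Omega$, the following assertions hold with constants independent of $L$.

\noindent1. For $t\le t_r$ we have $|\mathcal K_t(x,y)|\le Ct^{-1-d/2}{\rm e}^{-c|x-y|^2/t}$.

\noindent2. For $t>t_r$ we have $\mathcal K_t(x,y)=\int_\Omega k_t(x)\otimes k_t(y)$, where $k_t(x)\in L^2(\Omega;\R^d)$ and
\[
\|k_t(x)\|^2\le Ct_r^{-1}t^{-d/2}{\rm e}^{-16\lambda t}.
\]
3. Let $\mathcal H=\int_0^{t_r}\mathcal K_t\dd t$. If $r/2\le|x-y|\le10dr$ and $|y'-y|\le r/4$, then
\[
|\mathcal H(x,y)p|\ge c_0r^{-d}|p|\quad(p\in\R^d),\qquad|\mathcal H(x,y')-\mathcal H(x,y)|\le Cr^{-d}(|y'-y|/r)^\alpha.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:holder}, the interior gradient estimate for parabolic equations in divergence form holds uniformly on cylinders of radius at most $h$. Applied to Aronson's bound in each variable, at scale $\sqrt t$, it gives the first assertion.

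Applied at scale $Lr$ to ${\rm e}^{-tA}v$, which is bounded by $Ct^{-d/4}\|v\|$, it gives $\|\nabla_xG_{t/4}(x,\cdot)\|\le Ct_r^{-1/2}t^{-d/4}$ for $t>t_r$. The second assertion follows with $k_t(x)=\Pi^\perp{\rm e}^{-tA/4}\nabla_xG_{t/4}(x,\cdot)$.

For the third, center the coordinates at $x$ and dilate by $1/r$. The function $w=r^{d-2}\int_0^{t_r}G_t\dd t$ then satisfies $0\le w\le C|x-y|^{2-d}$. In each variable it solves
\[
-\dv(a\nabla w)=\delta-r^dG_{t_r}
\]
on a ball of radius $L$, where now $[a]_\alpha\le L^{-\alpha}$. The last term and its gradient in either variable are $O(L^{-d})$ on the ball of radius $L/2$. Schauder estimates in each variable give $|\nabla w|\le C|x-y|^{1-d}$, and uniform H\"older bounds for $\nabla_x\nabla_yw$ away from the diagonal. This proves the second inequality.

Now consider any sequence of such functions with $L\to\infty$. A subsequence converges, together with its mixed derivatives away from the diagonal, to the decaying fundamental solution of an operator with constant coefficients. After a linear change of variables, the mixed derivative of this limit is a nonzero multiple of $|\xi|^{-d}(I-d\,\xi\otimes\xi/|\xi|^2)$, where $\xi=x-y$. This matrix is invertible. The first inequality therefore holds for all large $L$.
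\end{proof}

\section{On the relation between randomness and the decay of sums of eigenfunctions}\label{sec:random}

We assume (C1)--(C3), with $\Omega$ Lipschitz. Fix exponents
\[
\frac d{2(d-1)}<\gamma_0<\gamma_1<\gamma_2<\gamma<1.
\]
Let $\lambda$ be large and $\lambda^{-\gamma_0}\le\eps\le1$. In this section we abbreviate $a_\eps$ and $A_\eps$ to $a$ and $A$, and we put
\[
h=\lambda^{-\gamma_1},\qquad K=\lambda^{\gamma_2},\qquad m=\lceil\lambda^{d/2}\log^2\lambda\rceil,\qquad b(x)=\partial_{s_1}F(x/\eps,g(x/\eps)).
\]
Fix a ball containing $\overline\Omega$. A realization is called \emph{regular} if the $C^\alpha$ norm of $g$ on the dilate of this ball by $1/\eps$ is at most $\log\lambda$. By Fernique's theorem and a covering by unit balls, this fails with probability at most $C{\rm e}^{-c\log^2\lambda}$. For regular realizations,
\begin{equation}\label{eq:reg}
[a]_\alpha+[b]_\alpha\le h^{-\alpha},\qquad|b(x)\xi|\ge\lambda^{-C_1}|\xi|,
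\end{equation}
with a fixed exponent $C_1$. In particular the results of Section \ref{sec:back} apply.

Let $r_0$ be the largest power of $2$ not exceeding $\lambda^{-C_0-d}$. Let $\rho=\lambda^{-C_2}$, where $C_2$ is fixed so large that
\begin{equation}\label{eq:rho}
(\rho\lambda^2/r_0)^\alpha\le\lambda^{-C_1-1}.
\end{equation}
Set $C_*=600\sqrt d$. Two large constants $L$ and $N$ will be fixed below, in this order, and $\lambda$ is then taken large. Constants denoted by $C$ do not depend on $\lambda$, $\eps$, $N$ or the realization.

A \emph{scale} is a power of $2$ in $[r_0,h/L]$. An \emph{array} at scale $r$ is a family of $m$ pairs $x_i\in r_0\Z^d$, $y_i\in\Omega\cap\rho\Z^d$ such that
\[
r/2\le|x_i-y_i|\le10dr,\qquad\dist(y_i,\partial\Omega)\ge L^2r,\qquad|y_i-y_j|\ge L^2r\quad(i\ne j).
\]
There are at most $\lambda^{Cm}$ arrays, all scales included. Fix $\zeta\in C_c^\infty(B(0,1))$ with $0\le\zeta\le1$ and $\zeta(0)=1$. Put $B_i=B(y_i,\rho)$ and $\zeta_i=\zeta((\cdot-y_i)/\rho)$.

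We say that $f\in V_\lambda(A)$ \emph{drops along the array} if the functions $v_k=(A/4\lambda)^kf$ and the vectors $p_i=\int\zeta_i\,b\nabla f$ satisfy, for every $i$,
\begin{gather}
\sum_{k\ge0}\|\nabla v_k\|_{L^2(B_i)}\le1,\label{eq:D1}\\
|p_i|\ge\rho^{d+1},\qquad\sum_{k\ge0}\int\zeta_i|b\nabla v_k|\le C_*|p_i|,\label{eq:D2}\\
|\nabla f(x_i)|\le\lambda^{-N}.\label{eq:D3}
\end{gather}
We shall prove that this is extremely unlikely. The first step shows that dipoles placed at the points $y_j$ act almost independently on the gradients at the points $x_i$.

\begin{lemma}\label{lem:rank}
The constant $L$ can be chosen so that the following holds for large $\lambda$. Consider an array at scale $r$, and the kernel $\mathcal K_t$ of any operator as in Section \ref{sec:back}. Let $X_{j,k}$ be vector fields supported in $B_j$ such that
\[
p_j:=\int X_{j,0}\ne0,\qquad\sum_{k\ge0}\int|X_{j,k}|\le C_*|p_j|.
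\]
Then there are unit vectors $e_1,\dots,e_m$ such that the matrix
\[
\mathcal R_{ij}=\frac1{|p_j|}\int_0^\infty\sum_{k\ge0}\frac{(4\lambda t)^k}{k!}\int e_i\cdot\mathcal K_t(x_i,y)X_{j,k}(y)\dd y\dd t
\]
has at least $2m/3$ singular values larger than $1$.
\end{lemma}

\begin{proof}
Write $\mathcal R=\mathcal R'+\mathcal R''$, where the two terms correspond to $t\le t_r$ and $t>t_r$. Note that $\lambda t_r\le\lambda h^2\to0$ and $\rho/r\to0$ as $\lambda\to\infty$. In this proof the constants do not depend on $L$.

Let $e_i$ be the direction of $\mathcal H(x_i,y_i)p_i$. By the third assertion of Lemma \ref{lem:kernel}, the term $k=0$ contributes at least $(c_0-o(1))r^{-d}$ to $\mathcal R'_{ii}$. By the first assertion, the terms $k\ge1$ contribute $O(\lambda t_rr^{-d})$. For $i\ne j$, the first assertion gives
\[
|\mathcal R'_{ij}|\le C|y_i-y_j|^{-d}\exp(-c|y_i-y_j|^2/t_r).
\]
Since the $y_i$ are $L^2r$-separated, these entries have row and column sums at most $CL^{-2d}r^{-d}$. By Schur's test, all the singular values of $\mathcal R'$ are at least $c_0r^{-d}/2$ when $L$ is large.

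For a fixed $t>t_r$, the integrand of $\mathcal R''$ is a matrix of inner products $\langle\alpha_i,\beta_j\rangle$ in $L^2(\Omega)$. Its trace norm is at most $(\sum\|\alpha_i\|^2)^{1/2}(\sum\|\beta_j\|^2)^{1/2}$. By the second assertion of Lemma \ref{lem:kernel}, the trace norm of $\mathcal R''$ is therefore at most
\[
Cm\int_{t_r}^\infty t_r^{-1}t^{-d/2}{\rm e}^{-12\lambda t}\dd t\le CmL^{-d}r^{-d}.
\]
For large $L$, at most $m/4$ singular values of $\mathcal R''$ exceed $c_0r^{-d}/4$. Weyl's inequalities give the conclusion, since $c_0r^{-d}/4>1$.
\end{proof}

\begin{proposition}\label{prop:prob}
The constant $N$ can be chosen so that, for large $\lambda$, the following event has probability at most $\lambda^{-m}$: the realization is regular and some $f\in V_\lambda(A)$ drops along some array.
\end{proposition}

\begin{proof}
The sets considered below are projections of Borel sets, hence measurable for the completed measures. Fix an array and let $\mathcal B=\bigcup_iB_i$.

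\emph{Step 1: conditioning.} By the lower bound in (C1), the functions $\zeta_i(\eps\,\cdot)$ belong to the Cameron--Martin space of $g_1$, with norms at most $\lambda^C$. Let $\mathsf G$ be their Gram matrix in that space. We can write
\[
g_1=g_1^\perp+\sum_{i=1}^m\mathsf t_i\,\zeta_i(\eps\,\cdot),
\]
where $\mathsf t\in\R^m$ is a centered Gaussian vector with covariance $\mathsf G^{-1}$, independent of $g_1^\perp$ (see \cite{Bog}). By Hadamard's inequality, the density of $\mathsf t$ is at most $(\det\mathsf G)^{1/2}\le\lambda^{Cm}$.

Freeze $g_1^\perp,g_2,\dots,g_{n_0}$. Let $\mathcal T$ be the set of those $\mathsf t$ for which the realization is regular and some $f$ drops along the array. We shall prove that its Lebesgue measure satisfies
\begin{equation}\label{eq:volume}
|\mathcal T|\le\lambda^{Cm}\eta^{m/2},\qquad\text{where }\eta=\lambda^{-N/2}.
\end{equation}
Multiplying by the bound on the density and by the number of arrays then gives the probability bound $\lambda^{(C-N/4)m}$, which proves the proposition.

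By regularity, $\mathcal T$ lies in a cube of side $2\log\lambda$. Divide it into at most $(3\eta^{-1}\log\lambda)^m$ boxes of side $\eta$. In a box meeting $\mathcal T$, pick a reference point $\mathsf t^0\in\mathcal T$. Let $a^0$, $A^0$, $\Pi$ and $\mathcal K_t$ be the objects associated with $\mathsf t^0$, and let $n\le C\lambda^{d/2}$ be the rank of $\Pi$. We study the pairs $(\mathsf t,f)$ such that $\mathsf t\in\mathcal T$ belongs to this box and $f$ drops along the array for the parameter $\mathsf t$. The difference $a-a^0$ is supported in $\mathcal B$ and is $O(\eta)$.

\emph{Step 2: the functions $f$ fall into few classes.} We have
\[
A^0v_k=4\lambda v_{k+1}+\dv((a-a^0)\nabla v_k).
\]
Set $\mathsf e_k=\|(A^0)^{1/2}\Pi^\perp v_k\|$. Testing against $\Pi^\perp v_k$ and using \eqref{eq:D1}, we get $\mathsf e_k\le\frac18\mathsf e_{k+1}+C\eta\sqrt m$. Since $\mathsf e_k\to0$, it follows that $\mathsf e_k\le C\eta\sqrt m$ for all $k$.

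Consequently $\nabla v_k|_{\mathcal B}$ lies within $C\eta\sqrt m$ of the fixed subspace
\[
E=\{\nabla w|_{\mathcal B}\ |\ w\in{\rm Ran}\,\Pi\}\subset L^2(\mathcal B;\R^d),\qquad\dim E\le n.
\]
By \eqref{eq:D1} its norm is at most $\sqrt m$. Let $J=\lceil\log(1/\eta)\rceil$. Partition the ball of radius $\sqrt m$ in $E$ into at most $(C\sqrt m/\eta)^n$ cells of diameter $\eta$. Classify the pairs $(\mathsf t,f)$ by the cells containing the projections of $\nabla v_k|_{\mathcal B}$ on $E$, for $k<J$. The number of classes is at most
\[
(C\sqrt m/\eta)^{nJ}\le\exp(C_N\lambda^{d/2}\log^2\lambda)\le\lambda^m.
\]
Choose a representative $(\mathsf t^*,f^*)$ in a given class, and mark the associated objects with a star. Every pair in this class satisfies
\begin{equation}\label{eq:class}
\|\nabla v_k-\nabla v_k^*\|_{L^2(\mathcal B)}\le C\eta\sqrt m\qquad(k<J).
\end{equation}

\emph{Step 3: within a class, $\mathsf t$ nearly solves a fixed linear system.} Since $f$ is a finite sum of eigenfunctions, ${\rm e}^{tA}f=\sum_k(4\lambda t)^kv_k/k!$ is defined for all $t$, and
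\[
\frac{\rm d}{{\rm d}t}\big({\rm e}^{-tA^0}{\rm e}^{tA}f\big)=-{\rm e}^{-tA^0}\dv\big((a-a^0)\nabla{\rm e}^{tA}f\big).
\]
Integrate this identity over $(0,t_r)$, and integrate its image under $\Pi^\perp$ over $(t_r,\infty)$. The boundary term at infinity vanishes, since $\|\Pi^\perp{\rm e}^{-tA^0}{\rm e}^{tA}f\|\le{\rm e}^{-31\lambda t}\|f\|$. With $w=\Pi\,{\rm e}^{-t_rA^0}{\rm e}^{t_rA}f$, we obtain
\begin{equation}\label{eq:duhamel}
\nabla f(x_i)=\nabla w(x_i)-\int_0^\infty\sum_{k\ge0}\frac{(4\lambda t)^k}{k!}\int_{\mathcal B}\mathcal K_t(x_i,y)\,(a-a^0)\nabla v_k\dd y\dd t.
\end{equation}
By Lemma \ref{lem:kernel}, $|\mathcal K_t(x_i,y)|\le\lambda^C{\rm e}^{-16\lambda t}$ for $y\in\mathcal B$ and all $t>0$. So the term of index $k$ is bounded by $\lambda^C4^{-k}\|(a-a^0)\nabla v_k\|_{L^2(\mathcal B)}$.

Put $\mathsf s=\mathsf t-\mathsf t^0$ and $X_{j,k}=\zeta_jb^*\nabla v_k^*$. By (C2), $a-a^0=\sum_j\mathsf s_j\zeta_jb^*+O(\eta^2)$. Together with \eqref{eq:D1} and \eqref{eq:class}, this shows that
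\[
\Big\|(a-a^0)\nabla v_k-\sum_j\mathsf s_jX_{j,k}\Big\|_{L^2(\mathcal B)}\le
\begin{cases}\lambda^C\eta^2&(k<J),\\ \lambda^C\eta&(k\ge J).\end{cases}
\]
By \eqref{eq:D2}, Lemma \ref{lem:rank} applies to the fields $X_{j,k}$. It provides vectors $e_i$ and a matrix $\mathcal R$ which depend only on the class. Let
\[
\mathcal R_*=\mathcal R\,{\rm diag}(|p_j^*|),\qquad E'=\{(e_i\cdot\nabla w(x_i))_{i\le m}\ |\ w\in{\rm Ran}\,\Pi\}.
\]
Since $4^{-J}\le\eta$ and $\lambda^{-N}=\eta^2$, formulas \eqref{eq:duhamel} and \eqref{eq:D3} yield
\begin{equation}\label{eq:linear}
\dist(\mathcal R_*\mathsf s,E')\le\lambda^C\eta^2.
\end{equation}

\emph{Step 4: the volume.} We have $\dim E'\le n=o(m)$ and $|p_j^*|\ge\rho^{d+1}$. Hence the composition of $\mathcal R_*$ with the orthogonal projection on $(E')^\perp$ has at least $m/2$ singular values larger than $\rho^{d+1}$. In a basis of its right singular vectors, \eqref{eq:linear} confines at least $m/2$ coordinates of $\mathsf s$ to intervals of length $\lambda^C\eta^2$. The other coordinates are at most $\eta\sqrt m$ in modulus.

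Thus each class occupies a set of parameters of measure at most $\lambda^{Cm}\eta^{3m/2}$. Summing over classes and boxes proves \eqref{eq:volume}.
\end{proof}

Let $\mathcal G(\lambda,\eps)$ be the event that the realization is regular and that no element of $V_\lambda(A)$ drops along any array. We have shown that
\begin{equation}\label{eq:good}
\Prob(\mathcal G(\lambda,\eps))\ge1-C{\rm e}^{-c\log^2\lambda}.
\end{equation}
We now describe what this event means for a function $f\in V_\lambda(A)$ with $\|f\|=1$. Define its \emph{level} by
\[
\ell(x)=\max\{\log|\nabla\ff(x)|,-K\}.
\]
A closed dyadic cube $Q\subset\Omega$ is \emph{admissible} if its side $r$ is a scale and $\dist(Q,\partial\Omega)\ge2L^2r$. An admissible cube is \emph{bad} if the oscillation of $\ell$ on $Q\cap r_0\Z^d$ exceeds $2(N+1)\log\lambda$, and \emph{good} otherwise.

\begin{proposition}\label{prop:count}
On $\mathcal G(\lambda,\eps)$, for every such $f$ and every scale $r$, there are at most $CKm$ bad cubes of side $r$.
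\end{proposition}

\begin{proof}
Let $Q$ be bad. Choose a point of $r_0\Z^d$ whose distance to every point of $Q$ is between $r$ and $3dr$. Its level differs by more than $(N+1)\log\lambda$ from that of some lattice point of $Q$. We thus find $x,y\in r_0\Z^d$ near $Q$ with
\[
r\le|x-y|\le3dr,\qquad|\nabla\ff(y)|\ge{\rm e}^{-K},\qquad|\nabla\ff(x)|\le\lambda^{-N-1}|\nabla\ff(y)|.
\]
As long as $|\nabla\ff|$ exceeds twice its value at $y$ somewhere in $B(y,r_0\lambda^{-2})$, move $y$ to such a point. By \eqref{eq:schauder}, $|\nabla\ff|\le\lambda^C$ in the region concerned, so the process stops after at most $\lambda$ moves. Call the final point $y'$. Then $|y'-y|\le r_0/\lambda$ and
\[
|\nabla\ff|\le2|\nabla\ff(y')|\quad\text{on }B(y',r_0\lambda^{-2}).
\]
By \eqref{eq:schauder}, \eqref{eq:reg} and \eqref{eq:rho}, the function $Y=b\nabla\ff$ satisfies
\begin{equation}\label{eq:const}
|Y-Y(y')|\le\tfrac12|Y(y')|\quad\text{on }B(y',2d\rho).
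\end{equation}

The integer part of $\log|\nabla\ff(y')|$ takes at most $2K$ values. Suppose that there are more than $CKm$ bad cubes, with $C$ large. Then we can select $2m$ of them which are at mutual distance at least $2L^2r$ and for which this integer is the same. Denote their points by $x_i$ and $y_i'$, and let $y_i$ be a point of $\rho\Z^d$ nearest to $y_i'$. Any $m$ of the pairs $(x_i,y_i)$ form an array. After multiplying $f$ by a constant, we have
\[
1\le|\nabla\ff(y_i')|\le{\rm e},\qquad|\nabla\ff(x_i)|\le{\rm e}\,\lambda^{-N-1}.
\]

These bounds concern the vector $\ff$, and we need a single element of $V_\lambda(A)$. Keeping the realization of the medium fixed, take auxiliary independent standard Gaussian variables $\xi_j$ and put
\[
\widetilde f=\sum_{j\ge0}\xi_jf_j\in V_\lambda(A),\qquad v_k=(A/4\lambda)^k\widetilde f=2^{-k}\sum_{j\ge0}\xi_jf_{j+k}.
\]
Pointwise, $\mathbb E|\nabla v_k|\le2^{-k}|\nabla\ff|$ and $\mathbb E|b\nabla v_k|\le2^{-k}|Y|$. Fix $i$. By Markov's inequality, \eqref{eq:D1} and \eqref{eq:D3} hold for $\widetilde f$ with probability $1-o(1)$.

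Put $\mathsf y_i=|Y(y_i')|\int\zeta_i\ge c\lambda^{-C_1}\rho^d$. By \eqref{eq:const} and Markov's inequality,
\[
\sum_k\int\zeta_i|b\nabla v_k|\le30\,\mathsf y_i
\]
with probability at least $9/10$. Again by \eqref{eq:const}, $p_i=\int\zeta_ib\nabla\widetilde f$ is a centered Gaussian vector with $\mathbb E|p_i|^2\ge\mathsf y_i^2/4$. One of its coordinates has variance at least $\mathsf y_i^2/(4d)$. Hence $|p_i|\ge\mathsf y_i/(20\sqrt d)$ with probability at least $9/10$. These two bounds imply \eqref{eq:D2}.

For each $i$, conditions \eqref{eq:D1}--\eqref{eq:D3} therefore hold with probability at least $1/2$. For some value of $(\xi_j)$ they hold for $m$ indices simultaneously. Then $\widetilde f$ drops along an array, which is excluded on $\mathcal G(\lambda,\eps)$.
\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:rough}}\label{sec:proof}

We keep the notation of Section \ref{sec:random}; constants may now depend on $N$. The count of bad cubes gives the spectral inequality at high frequencies.

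\begin{proposition}\label{prop:high}
For every nonempty open $\omega\subset\Omega$ there is a deterministic $\lambda_\omega$ such that, if $\lambda\ge\lambda_\omega$ and $\lambda^{-\gamma_0}\le\eps\le1$, then on $\mathcal G(\lambda,\eps)$
\[
\|f\|\le{\rm e}^{\lambda^\gamma}\|f\|_{L^2(\omega)}\qquad(f\in V_\lambda(A_\eps)).
\]
\end{proposition}

\begin{proof}
Let $\|f\|=1$, and let $W=CKm\le\lambda^d$ be the bound in Proposition \ref{prop:count}. Consider a cube $\mathcal C\subset\Omega$ with sides parallel to the axes, of side $R\ge c\lambda^{-C_0}$, such that $\dist(\mathcal C,\partial\Omega)\ge R$. We first claim that, for each fixed $\delta>0$, there is a number $\ell_{\mathcal C}$ such that
\begin{equation}\label{eq:median}
|\ell(x)-\ell_{\mathcal C}|\le C_\delta(W^{1/d}+h^{-1})\log\lambda
\end{equation}
for all but a fraction $\delta$ of the points $x\in\mathcal C\cap r_0\Z^d$.

Let $r_*$ be the largest scale not exceeding $R/(4L^2)$. All dyadic cubes of side between $r_0$ and $r_*$ which meet $\mathcal C$ are admissible. Choose two independent uniformly distributed lattice points of $\mathcal C$, and join them by changing their coordinates one at a time. Each of the $d$ segments of this path lies on a uniformly distributed lattice line. A given cube of side $r\ge r_0$ thus meets the path with probability at most $C(r/R)^{d-1}$. In particular, the path meets a bad cube of side $r_0$ with probability at most $CW(r_0/R)^{d-1}=o(1)$.

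Outside this event, the path is covered by the cubes which are maximal among the good cubes of side at most $r_*$. Such a cube has side $r_*$ or has a bad parent. Moreover, the path meets at most $CR/r$ dyadic cubes of side $r$. The expected number of maximal good cubes met by the path is therefore at most
\[
\frac{CR}{r_*}+C\sum_{r\ {\rm dyadic}}\min\Big\{\frac Rr,\ W\Big(\frac rR\Big)^{d-1}\Big\}\le C(h^{-1}+W^{1/d}).
\]
On the lattice points of each of these cubes, $\ell$ oscillates by at most $2(N+1)\log\lambda$. By Markov's inequality, the levels of the two endpoints differ by at most the right-hand side of \eqref{eq:median}, except with probability $\delta$. Fixing one endpoint suitably proves the claim.

Choose nonempty open sets $\omega''\Subset\omega'\Subset\omega$. Since $\Omega$ is connected and Lipschitz, the cube given by Lemma \ref{lem:local} can be joined to a fixed cube in $\omega''$ by a chain of $O(\log\lambda)$ cubes $\mathcal C$ as above, in which two consecutive cubes share a fixed fraction of their lattice points. Take $\delta$ smaller than half that fraction. By \eqref{eq:median}, the total variation of $\ell_{\mathcal C}$ along the chain is at most
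\[
C(W^{1/d}+h^{-1})\log^2\lambda=o(K).
\]
Here we used $\gamma_1<\gamma_2$ and $\frac12+\frac{\gamma_2}d<\gamma_2$; the latter is the condition $\gamma_2>\frac d{2(d-1)}$. On the first cube $\ell\ge-C$. Hence $\ell>-K/2$ at some point of $\omega''$, and \eqref{eq:schauder} gives
\[
\|\ff\|_{L^2(\omega')}\ge\lambda^{-C}{\rm e}^{-K/2}.
\]
The components $f_j$ with $j>2K$ contribute at most $C2^{-2K}$ to the left-hand side. For $j\le2K$, Lemma \ref{lem:wave} and Cauchy's inequalities at $z=0$ give
\[
\|f_j\|_{L^2(\omega')}\le(2j)!\,{\rm e}^{C\sqrt\lambda}\|f\|_{L^2(\omega)}^\vartheta.
\]
We conclude that $\|f\|_{L^2(\omega)}\ge\exp(-CK\log\lambda)\ge\exp(-\lambda^\gamma)$ for large $\lambda$.
\end{proof}

To pass to the $L^1$ norm we use the following consequence of \eqref{eq:weyl}:
\begin{equation}\label{eq:L1}
\|f\|_{L^2(\omega)}^2\le C\lambda^{d/4}\|f\|\,\|f\|_{L^1(\omega)}\qquad(f\in V_\lambda(A_\eps)).
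\end{equation}
The passage from a spectral inequality to controls is the method of Lebeau and Robbiano \cite{LR}. The version we need is proved in the Appendix.

\begin{lemma}\label{lem:LR}
If $0<\gamma<1$ and \eqref{eq:spectral} holds, then \eqref{eq:cost} holds with a constant depending only on $\gamma$, on $|\omega|$ and on the constant in \eqref{eq:spectral}.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
Choose $\gamma_0\in(\frac34,\gamma)$. This is allowed in Section \ref{sec:random}, since $\frac d{2(d-1)}\le\frac34$. Choose a nonempty open $\omega'\Subset\omega$, and let $\kappa$ be given by Proposition \ref{prop:low}. For $\eps$ below a suitable threshold, set
\[
\mathcal E_\eps=\{\Theta_\eps\le\eps^{-\kappa}\}\cap\bigcap_{2^j\ge\eps^{-1/\gamma_0}}\mathcal G(2^j,\eps).
\]
For the remaining values of $\eps$, take $\mathcal E_\eps$ empty. By \eqref{eq:theta} and \eqref{eq:good}, $\Prob(\mathcal E_\eps)\ge1-C_q\eps^q$ for every $q$.

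On $\mathcal E_\eps$ we have $\|f\|\le{\rm e}^{C\lambda^\gamma}\|f\|_{L^2(\omega)}$ for all $\lambda\ge1$ and $f\in V_\lambda(A_\eps)$. For $\lambda\le\eps^{-1/\gamma_0}$, this follows from Proposition \ref{prop:low} and Lemma \ref{lem:wave}. For larger $\lambda$, it follows from Proposition \ref{prop:high}, applied to the next power of $2$. Now \eqref{eq:L1} gives \eqref{eq:spectral}, and Lemma \ref{lem:LR} gives \eqref{eq:cost}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rough}]
Choose $\gamma_0\in(\frac d{2(d-1)},\gamma)$. By \eqref{eq:good} and the Borel--Cantelli lemma, almost surely $\mathcal G(2^j,\eps)$ occurs for all large $j$. These events do not depend on $\omega$. Proposition \ref{prop:high} and \eqref{eq:L1} then give \eqref{eq:spectral} for all large $\lambda$. Since the spaces $V_\lambda(A_\eps)$ increase with $\lambda$, the inequality holds for all $\lambda\ge1$ after enlarging $C$. We conclude by Lemma \ref{lem:LR}.
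\end{proof}

\section{Examples, comments and open questions}\label{sec:final}

We give two applications. The first concerns a single medium and the second is the problem from the Introduction.

\begin{example}
Let $a_*$ be any bounded, uniformly elliptic, symmetric matrix field which is uniformly H\"older continuous. Let $g$ be a scalar Mat\'ern field. For every sufficiently small $\delta>0$, the matrix
\[
a=a_*+\delta\tanh(g)\,I
\]
satisfies (C1)--(C3). By Theorem \ref{th:rough}, the corresponding heat equation on any bounded Lipschitz domain is almost surely null controllable from every nonempty open set, in every time.

One may take for $a_*$ the coefficient of Filonov \cite{Fil}, which has a compactly supported eigenfunction. For $\delta=0$ the equation is then not even approximately controllable from the complement of that support. So this obstruction is almost surely destroyed by an arbitrarily small random perturbation.
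\end{example}

\begin{example}
The field $a=a_1+\tanh(g)\,a_2$ of the Introduction satisfies (C1)--(C4) with $\nu=\nu'=\frac12$. One may add to it any sufficiently small, bounded, Lipschitz function of further independent Gaussian fields as in (C1), with values in the symmetric matrices. No isotropy is needed, and the random fluctuations need not be small.
\end{example}

\begin{proof}[Proof of Proposition \ref{prop:time}]
By Theorem \ref{th:rough}, almost surely each system with $\eps=\eps_j$ is null controllable with bounded controls. After a long enough free decay the required control is admissible. Weak-$*$ compactness then shows that $(TP)_{\eps_j}$ has a solution.

The problem $(TP)_0$ has a unique optimal control, and this control saturates the constraint on $(0,\tau_0^*)$. More precisely, $\|u_0^*(t)\|_{L^2(\omega)}=M$ almost everywhere if $p=2$, and $|u_0^*|=M$ almost everywhere if $p=\infty$. See Wang \cite{Wang} and Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ}; a linear change of variables reduces $A_0$ to the Laplacian.

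By the Borel--Cantelli lemma, almost surely $\mathcal E_{\eps_j}$ occurs and $\Theta_{\eps_j}\le\eps_j^{-1/4}$ for all large $j$. Fix such a realization. By Proposition \ref{prop:res} and the Trotter--Kato theorem, ${\rm e}^{-tA_{\eps_j}}\to{\rm e}^{-tA_0}$ strongly, locally uniformly in $t$. Hence $z_{\eps_j}(\tau_0^*;\psi,u_0^*)\to0$ in $L^2(\Omega)$. Given $\delta>0$, the uniform estimate \eqref{eq:cost} steers this state to zero in the additional time $\delta$, by a control which is admissible for large $j$. Thus $\limsup\tau^*_{\eps_j}\le\tau_0^*$.

Along a subsequence, $\tau^*_{\eps_j}\to\tau\le\tau_0^*$ and $u^*_{\eps_j}\to u$ weakly in $L^2$, with $u$ admissible. The semigroups are self-adjoint and converge strongly, so we may pass to the weak limit in Duhamel's formula. This gives $z_0(T;\psi,u)=0$ for every $T>\tau$, hence also for $T=\tau$. Therefore $\tau=\tau_0^*$ and $u=u_0^*$, and the whole sequences converge. Finally, since $u_0^*$ saturates the constraint,
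\[
\|u^*_{\eps_j}\|_{L^2}^2\le(\tau^*_{\eps_j}/\tau_0^*)\,\|u_0^*\|_{L^2}^2.
\]
The weak convergence is therefore strong.
\end{proof}

We close with the limits of the method. First, it needs randomness at arbitrarily small scales, which can be varied in one cell without changing the others. It does not apply to the periodic media of \cite{TWW}, nor to checkerboards with one random value per cell.

Second, the exponent $\frac d{2(d-1)}$ equals $1$ when $d=2$, which is why the plane is excluded. For $d\ge3$ we do not know whether \eqref{eq:spectral} holds with the exponent $\frac12$ of the smooth theory. Proposition \ref{prop:low} gives that exponent only for $\lambda\le\eps^{-\beta}$ with $\beta<\frac43$.

Third, H\"older continuity is used in Lemma \ref{lem:kernel} to show that a local change of conductivity is felt nearby. It would be interesting to know whether Theorem \ref{th:rough} remains true for random perturbations of an arbitrary bounded measurable matrix.

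\section{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:res}]
We may assume that $\eps\mu\le1$, since both resolvents have norm at most $\mu^{-2}$. Let $\|f\|=1$ and $w_\eps=(A_\eps+\mu^2)^{-1}f$. We have $\|w_\eps\|\le\mu^{-2}$, $\|\nabla w_\eps\|\le C/\mu$ and $\|w_0\|_{H^2}\le C$. Let $\Sigma$ be the set of points of $\Omega$ within $2\eps$ of the boundary. The trace inequality $\|v\|^2_{L^2(\Sigma)}\le C\eps\|v\|\,\|v\|_{H^1}$ gives
\[
\|\nabla w_0\|_{L^2(\Sigma)}\le C(\eps/\mu)^{1/2}.
\]
Let $\zeta$ be a cutoff vanishing near $\partial\Omega$, equal to $1$ outside $\Sigma$, with $|\nabla\zeta|\le C/\eps$. Put $\widetilde w=w_0+\eps\phi_i\,\zeta\,\partial_iw_0$, where the correctors are evaluated at $x/\eps$ and repeated indices are summed. Then $\|\widetilde w-w_0\|\le C\eps\Theta_\eps/\mu$. By \eqref{eq:corr} and the skew-symmetry of $\sigma_i$,
\[
(A_\eps+\mu^2)(w_\eps-\widetilde w)=\dv X-\mu^2(\widetilde w-w_0),
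\]
where
\[
X=(1-\zeta)(a_\eps-a_0)\nabla w_0+\eps(\phi_ia_\eps-\sigma_i)\nabla(\zeta\partial_iw_0).
\]
We can write $X=X_1+X_2$, where $\|X_1\|\le C\eps\Theta_\eps$, the field $X_2$ is supported in $\Sigma$, and $\|X_2\|\le C\Theta_\eps(\eps/\mu)^{1/2}$.

Since $\eps\le(\eps/\mu)^{1/2}$, the energy estimate gives $\|\nabla(w_\eps-\widetilde w)\|\le C\Theta_\eps(\eps/\mu)^{1/2}$. The same bound holds for $\|\nabla\widetilde w\|_{L^2(\Sigma)}$, and hence for $\|\nabla w_\eps\|_{L^2(\Sigma)}$.

Now let $\|f'\|=1$ and $w'=(A_\eps+\mu^2)^{-1}f'$. The preceding bounds on $w_\eps$ apply to $w'$. Testing the equation against $w'$ gives
\[
|\langle w_\eps-\widetilde w,f'\rangle|\le\|X_1\|\,\|\nabla w'\|+\|X_2\|\,\|\nabla w'\|_{L^2(\Sigma)}+\|\widetilde w-w_0\|\le C\eps\Theta_\eps^2/\mu.
\]
Together with the bound on $\widetilde w-w_0$, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:LR}]
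We use a telescoping series, as in \cite{LMiller,AEWZ}. It suffices to treat $T\le1$. Let $z(t)={\rm e}^{-tA_\eps}f$ with $f\in L^2(\Omega)$. For a large constant $D$, put
\[
T_j=2^{-j}T,\qquad\mu_j=DT_j^{-\gamma/(1-\gamma)},\qquad\lambda_j=\mu_j^{1/\gamma}.
\]
Then $\lambda_jT_j=D^{(1-\gamma)/\gamma}\mu_j$. For $t\in(\frac34T_j,T_j)$, split $z(t)$ at the frequency $\lambda_j$ and apply \eqref{eq:spectral} to the low part. This gives
\[
\|z(T_j)\|\le\|z(t)\|\le{\rm e}^{C'\mu_j}\Big(\|z(t)\|_{L^1(\omega)}+{\rm e}^{-\lambda_jT_j/4}\|z(T_{j+1})\|\Big),
\]
with $C'$ independent of $D$. Average over $t$ and multiply by ${\rm e}^{-2C'\mu_j}$. For large $D$ we obtain
\[
{\rm e}^{-2C'\mu_j}\|z(T_j)\|-{\rm e}^{-2C'\mu_{j+1}}\|z(T_{j+1})\|\le C\int_{T_{j+1}}^{T_j}\|z(t)\|_{L^1(\omega)}\dd t.
\]
Summing over $j\ge0$ yields $\|z(T)\|\le C{\rm e}^{2C'\mu_0}\|z\|_{L^1(\omega\times(0,T))}$. By the Hahn--Banach theorem and the duality between $L^1$ and $L^\infty$, this implies \eqref{eq:cost}.
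\end{proof}

\end{document}
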